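\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{openproblem}{Open Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bh}{\bm{h}}
\newcommand{\bR}{\bm{R}}
\newcommand{\bpi}{\bm{\pi}}
\newcommand{\cls}[1]{\mathsf{#1}}
\newcommand{\SZK}{\cls{SZK}}
\newcommand{\QSZK}{\cls{QSZK}}
\newcommand{\BPP}{\cls{BPP}}
\newcommand{\BQP}{\cls{BQP}}
\newcommand{\SD}{\mathrm{SD}}
\newcommand{\QSD}{\mathrm{QSD}}
\newcommand{\lbar}{\overline{\lambda}}

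\title{Zero knowledge with a random oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oracles that separate statistical zero knowledge ($\SZK$) from $\BPP$ have been known since 1991. They work by planting structure, and this leaves open whether a {\sl random} oracle also separates the two classes.

Our first result is that, with probability $1$ over a random oracle $R$, every problem in $\SZK^R$ reduces to the {\sl unrelativized} Statistical Difference problem, in deterministic polynomial time with access to $R$. Consequently, the promise versions of $\SZK$ and $\BPP$ differ relative to a random oracle if and only if they differ with no oracle at all.

We then turn to quantum zero knowledge and show that every problem in $\QSZK^R$ can be solved, in the worst case, with polynomially many classical queries to $R$. This gives a world with quantum-secure one-way functions in which $\QSZK=\cls{P}$. Both results come from a simulation theorem with exponentially small error for all functions with small fractional certificates, a family that includes trace distances and bounded low-degree polynomials. Its proof applies an inequality of Turturean to an exponentially {\sl tilted} version of total influence.
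\end{abstract}

\section{Introduction}

A circuit $C$ that is fed uniformly random bits defines a distribution over its outputs. For two such circuits, let $\SD(C_0,C_1)$ be the total variation distance between their output distributions. Sahai and Vadhan~\cite{SV03} proved that deciding whether this distance is large or small, the {\sl Statistical Difference} problem, is complete for $\SZK$. The class contains graph isomorphism, quadratic residuosity, and versions of the discrete logarithm and lattice problems.

Each of these examples has algebraic structure. A standard way to ask whether structure is necessary is to give the circuits access to a source of hardness that has none:

\begin{quote}
{\bf Zero knowledge with a random oracle:} Let $R$ be a uniformly random oracle~\cite{BG81}. Does $\SZK^R$ contain problems outside $\BPP^R$?
\end{quote}

Throughout, complexity classes are classes of {\sl promise} problems, and solving a problem means solving all of its instances.

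\paragraph{Separations with structured oracles.}
Aiello and H{\aa}stad~\cite{AH91a} gave an oracle relative to which $\SZK\not\subseteq\BPP$. Aaronson~\cite{Aar02} strengthened this to $\SZK\not\subseteq\BQP$, and Bouland, Chen, Holden, Thaler, and Vasudevan~\cite{BCHTV17} to $\SZK\not\subseteq\cls{PP}$. The hard instances satisfy rigid promises, such as being either one-to-one or two-to-one, that a random function almost never satisfies.

The question has a cryptographic counterpart. Average-case hardness of $\SZK$ implies one-way functions~\cite{Ost91}, and one may ask for a converse. Bitansky, Degwekar, and Vaikuntanathan~\cite{BDV17} ruled out black-box constructions of hard $\SZK$ problems from one-way permutations, and Bitansky and Degwekar~\cite{BD19} did so for collision-resistant hashing. These works supply the adversary with a purpose-built oracle that solves Statistical Difference, and they show that the primitive survives. They do not determine the power of $\SZK^R$ itself.

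\paragraph{Prior work on random oracles.}
Menda and Watrous~\cite{MW18} proved that $\cls{UP}^R\not\subseteq\QSZK^R$ with probability $1$. As for upper bounds, Smyth's theorem~\cite{Smy02,KSS11} turns two-sided certificates that exist for most oracles into a decision tree that is correct for all but a $\delta$ fraction of oracles. Its depth is polynomial in $1/\delta$. This suffices for most instances of a problem, but handling all $2^n$ instances calls for $\delta<2^{-n}$.

The corresponding question for $\BQP$, due to Fortnow and Rogers~\cite{FR99}, was resolved very recently. Turturean~\cite{Tur26} proved the Aaronson--Ambainis conjecture~\cite{AA14}, and with it that the acceptance probability of a $q$-query quantum algorithm can be estimated on all but a $\delta$ fraction of inputs with $\poly(q,1/\delta)$ classical queries. Cakan, Khurana, and Tomer~\cite{CKT26} improved this to $\poly(q,\log(1/\delta))$, proving a conjecture of Blanc, Docter, Strassle, and Tan~\cite{BDST26a}. It follows~\cite{BDST26a,CKT26} that $\BQP^R=\cls{P}^R$ with probability $1$ if and only if $\BQP=\BPP$. These theorems do not cover zero knowledge: by the collision lower bound~\cite{Aar02}, statistical distance cannot be approximated by the acceptance probability of an efficient quantum query algorithm.

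\subsection{Our results}

Our first result removes the oracle from an instance of Statistical Difference.

\begin{theorem}\label{thm:szk}
With probability $1$ over a random oracle $R$, every problem in $\SZK^R$ has a deterministic polynomial-time many-one reduction, with oracle access to $R$, to the unrelativized Statistical Difference problem.
\end{theorem}

The question above is therefore equivalent to its unrelativized version.

\begin{corollary}\label{cor:iff}
Let $\mathcal{C}$ be $\BPP$ or $\BQP$. The inclusion $\SZK^R\subseteq\mathcal{C}^R$ holds with probability $1$ if $\SZK\subseteq\mathcal{C}$, and with probability $0$ otherwise. If $\SZK=\BPP$ then in fact $\SZK^R=\cls{P}^R$ with probability $1$.
\end{corollary}

Since $\SZK\subseteq\cls{AM}$~\cite{AH91b}, any proof that $\SZK^R\ne\BPP^R$ for a random $R$ would also prove $\cls{P}\neq\cls{NP}$. Equivalences of this kind are not automatic: the relationship between $\cls{IP}$ and $\cls{PSPACE}$, for instance, changes under a random oracle~\cite{CCG94}.

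\paragraph{Quantum zero knowledge.}
The complete problem for $\QSZK$ asks for the trace distance between two efficiently preparable mixed states~\cite{Wat02}. Our second result shows that a random oracle does not create query hardness here either.

\begin{theorem}\label{thm:qszk}
Let $O$ be an $\cls{EXPSPACE}$-complete language. With probability $1$ over a random oracle $R$, we have $\QSZK^{O,R}=\cls{P}^{O,R}$. In particular, every problem in $\QSZK^R$ has a deterministic algorithm that makes polynomially many classical queries to $R$.
\end{theorem}

Quantum-secure one-way functions and collision-resistant hash functions exist relative to $(O,R)$ with probability $1$, because the query lower bounds of~\cite{BBBV97,Zha15} allow unbounded computation. Hence no relativizing argument derives even worst-case hardness of $\QSZK$ from these primitives. Unlike Theorem~\ref{thm:szk}, Theorem~\ref{thm:qszk} does not give an equivalence with the unrelativized question.

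\paragraph{A general simulation theorem.}
Both theorems rest on one property of statistical and trace distance. Write $\Delta(x,y)$ for the set of coordinates on which $x$ and $y$ differ, and $\lambda(S)$ for $\sum_{i\in S}\lambda_i$.

\begin{definition}[Smooth functions]\label{def:smooth}
A function $f:\zo^N\to[0,1]$ is {\sl $(T,\gamma)$-smooth} if every $x\in\zo^N$ has a vector $\lambda^x\in\mathbb{R}_{\ge0}^N$, its {\sl certificate}, such that $\|\lambda^x\|_1\le T$ and
\[
|f(x)-f(y)|\le\gamma+\lambda^x(\Delta(x,y))\qquad\text{for all }y\in\zo^N.
\]
\end{definition}

For $\gamma=0$ these are the fractional certificates of a real-valued function, as in~\cite{BDST26b}. We need the slack $\gamma$ to accommodate trace distance.

\begin{theorem}\label{thm:sim}
Let $T\ge1$ and $\gamma,\delta\in(0,1)$. For every $(T,\gamma)$-smooth $f$ there is a decision tree of depth $O(T^3\gamma^{-4}\log^3(2T/\delta))$ whose output is within $8\gamma$ of $f(x)$ for all but a $\delta$ fraction of inputs $x$.
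\end{theorem}

Agarwal and Ben-David~\cite{AB26} showed that every degree-$d$ polynomial $p:\zo^N\to[0,1]$ is $(O(d^2),0)$-smooth. So every such polynomial is $\varepsilon$-approximated, outside a $\delta$ fraction of inputs, by a tree of depth $O(d^6\varepsilon^{-4}\log^3(2d/\delta))$. This extends the simulation theorem of~\cite{CKT26} from quantum algorithms to all bounded polynomials. The bounds of~\cite{Tur26,HMP26} at that level of generality are polynomial in $1/\delta$.

\section{Proof overviews}

\subsection{Overview of the proof of Theorem~\ref{thm:sim}}

\paragraph{The algorithm.}
The algorithm repeats a single step. It makes up an input that is consistent with the answers received so far, samples a coordinate from the certificate of that input, and queries this coordinate of the true input. This is in the spirit of the eavesdropper of Impagliazzo and Rudich~\cite{IR89}, who runs a protocol on an invented oracle and then asks the real oracle the same questions. We prove that after few steps, $f$ takes nearly the same value on the true input as on a fresh consistent input, except with probability $\delta$.

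\paragraph{Rare events have little influence.}
A query to coordinate $i$ lowers the expected total influence by exactly the influence of $i$. The simulations of~\cite{AA14,Tur26,HMP26} use this to make {\sl additive} progress. An event of probability $\delta$ may be responsible for very little influence, so their progress per query is only $\poly(\delta)$.

We aim instead for {\sl multiplicative} progress, using a potential argument of Blanc, Koch, Lange, Strassle, and Tan~\cite{BKLST23}. For boolean functions with small certificates, they show that each query removes an inverse-polynomial fraction of the total influence, while a nonconstant function has total influence above an exponentially small floor. Geometric decay reaches such a floor in polynomially many steps.

\paragraph{Tilted influence.}
For real-valued $f$, the total influence may come mostly from small fluctuations around the median, and these are irrelevant to a rare large deviation. We therefore take as our potential the total $L_1$-influence of $e^{\beta F}$, where $F$ is a regularized version of $f$ and $\beta\approx\gamma^{-1}\log(1/\delta)$. Let $Z=\E[e^{\beta F}]$. At every point of the execution, one of two things holds:
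\begin{enumerate}
\item {\sl $Z$ is not much larger than $e^{\beta\cdot\mathrm{median}}$.} Then Markov's inequality bounds the upper tail of $f$ by $O(\delta)$.
\item {\sl $Z$ is dominated by the upper tail.} Then the potential is at most $2\beta TZ$, and the next query removes at least $Z/\poly(T,\beta)$ of it in expectation.
\end{enumerate}
The second case uses Turturean's weighted all-pairs inequality. We pair inputs in the tail with inputs below the median, and the resulting bound is {\sl linear} in the mass of the tail. The weights we choose depend on neither the threshold nor the tail, so the same queries handle the lower tail as well.

\subsection{Overview of the proofs of Theorems~\ref{thm:szk} and~\ref{thm:qszk}}

View the distance between two oracle circuits as a function $f$ of the oracle's truth table. This function is smooth, with certificates given by the query probabilities of the circuits. We take $\delta=4^{-n}$, which survives a union bound over all instances of length $n$. For Theorem~\ref{thm:qszk} this is enough, since an $\cls{EXPSPACE}$ oracle can find the tree of Theorem~\ref{thm:sim} by exhaustive search.

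Theorem~\ref{thm:szk} needs two more steps. First, the queries must be chosen efficiently. Sampling from a certificate just means running one of the circuits, so this is easy. Second, the fresh input is an exponentially long truth table and cannot be written into a circuit. We replace it with a function of bounded independence. This is sound because statistical distance can be approximated by constant-depth circuits in the truth table, and bounded independence fools such circuits~\cite{Bra10}. The idea of eliminating a random oracle with a generator for constant-depth circuits is due to Nisan and Wigderson~\cite{NW94}.

\section{Discussion and future work}

A random oracle makes $\cls{NP}$ hard~\cite{BG81}, whereas by Theorem~\ref{thm:szk} it contributes nothing to $\SZK$ beyond answers to polynomially many queries. The difference lies in smoothness. Planting one witness at a random location changes the answer to an $\cls{NP}$ question, but it is unlikely to move a statistical distance.

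The only part of the proof of Theorem~\ref{thm:szk} without a quantum analogue in this paper is the replacement of the fresh input by a succinct one.

\begin{openproblem}
Does $\QSZK^R$ reduce, with probability $1$, to the unrelativized trace distance problem?
\end{openproblem}

The average of $k$ bits is $(1,0)$-smooth, and a tree of depth $k/2$ misestimates it by at least $1/4$ with probability at least $2^{-k}$. So the depth in Theorem~\ref{thm:sim} must grow at least linearly in $\log(1/\delta)$.

\begin{openproblem}
Does depth $\poly(T/\gamma)\cdot\log(1/\delta)$ suffice in Theorem~\ref{thm:sim}?
\end{openproblem}

Finally, our certificates limit both how far $f$ can rise and how far it can fall. The value of a $\cls{QMA}$ protocol has certificates only of the second kind. It would be interesting to know whether such functions are approximated by DNFs of polynomial width, which would bear on $\cls{QMA}$ versus $\cls{NP}$ relative to a random oracle.

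\section{Basic results regarding statistical and trace distance}\label{sec:basic}

\subsection{Complete problems}

For an oracle $A$ and $\alpha\in\{\frac23,\frac9{10}\}$, the problem $\SD^A_\alpha$ is the following. Given two circuits with $A$-gates, distinguish between:
\begin{itemize}
\item[$\circ$] YES: their output distributions are at distance at least $\alpha$;
\item[$\circ$] NO: their output distributions are at distance at most $1-\alpha$.
\end{itemize}
Statistical Difference is $\SD_{2/3}$, with no oracle. The problem $\QSD^A_\alpha$ is defined in the same way for quantum circuits over a fixed gate set with efficiently computable amplitudes. The distance is then $\frac12\|\rho_0-\rho_1\|_1$, where $\rho_b$ is the reduced state on the output qubits of the $b$-th circuit.

We use the honest-verifier definitions of $\SZK$ and $\QSZK$, so our upper bounds also apply to the definitions with cheating verifiers. The completeness theorems for these classes use the simulator as a black box and hence relativize; see~\cite{BCHTV17,MW18} for their use in the presence of oracles.

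\begin{fact}[\cite{SV03,Wat02}]\label{fact:complete}
For every oracle $A$ and $\alpha\in\{\frac23,\frac9{10}\}$, the problems $\SD^A_\alpha$ and $\QSD^A_\alpha$ are complete for $\SZK^A$ and $\QSZK^A$ respectively, under polynomial-time many-one reductions with oracle $A$.
\end{fact}

We encode instances so that those of length $n$ have at most $n$ gates, inputs, and outputs, and query only strings of length at most $n$. Let $N<2^{n+1}$ be the number of such strings. An instance then defines its {\sl distance function} $f:\zo^N\to[0,1]$, which maps the truth table $x$ of $R$ on these strings to the distance between the two outputs. By padding, we may assume that each circuit has exactly $q$ gates for $R$, where $q\le 2n$ is a power of two.

\subsection{Distance functions are smooth}

\begin{lemma}\label{lem:sd-smooth}
The distance function of classical circuits $C_0,C_1$ is $(2q,0)$-smooth, with certificates
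\[
\lambda^x_i=\sum_{b\in\zo}\sum_{j=1}^q\Pr\big[\text{the $j$-th query of $C_b^x$ is to $i$}\big].
\]
\end{lemma}

\begin{proof}
Clearly $\|\lambda^x\|_1=2q$. Run $C_b^x$ and $C_b^y$ on the same random bits. The outputs agree unless the run on $x$ queries a coordinate in $\Delta(x,y)$. A union bound gives $\sum_b\SD(C_b^x,C_b^y)\le\lambda^x(\Delta(x,y))$, and the triangle inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:qsd-smooth}
For every $\gamma>0$, the distance function of two quantum circuits is $(4q^2/\gamma,\gamma)$-smooth.
\end{lemma}

\begin{proof}
Let $\psi_b^x$ be the final pure state of the $b$-th circuit. Let $W^{b,x}_i$ be the sum, over its $q$ queries, of the probability that measuring the query register just before the query gives $i$. Then $\|W^{b,x}\|_1\le q$. The hybrid argument~\cite{BBBV97} and the AM--GM inequality give
\[
\|\psi^x_b-\psi^y_b\|_2\le 2\sqrt{q\,W^{b,x}(\Delta(x,y))}\le\frac\gamma2+\frac{2q}{\gamma}\,W^{b,x}(\Delta(x,y)).
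\]
The left side bounds the trace distance between the corresponding reduced states. By the triangle inequality, $\lambda^x=\frac{2q}\gamma(W^{0,x}+W^{1,x})$ is a certificate.
\end{proof}

\section{A structural result for smooth functions}\label{sec:structural}

{\bf Notation.} Random variables are in {\bf boldface}. A {\sl restriction} $\pi$ fixes some of the coordinates, and the others are {\sl free}. We write $\bx\sim\pi$ for a uniform input consistent with $\pi$, and $x^{\oplus i}$ for $x$ with its $i$-th bit flipped. For a boolean function $G$ on a cube, $\Inf_i(G)=\Pr[G(\bx)\ne G(\bx^{\oplus i})]$ with $\bx$ uniform. We write $u_+$ for $\max\{u,0\}$.

Throughout this section, fix $T\ge1$, parameters $\gamma,\delta\in(0,1)$, and a $(T,\gamma)$-smooth function $f$ with certificates $\lambda^x$. Set
\[
\beta=\frac{\ln(32/\delta)}{\gamma},\qquad
\kappa=\frac{\gamma}{8T^3\beta^2},\qquad
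m=\Big\lceil\frac1\kappa\Big(\beta+\ln\frac1{\kappa\delta}\Big)\Big\rceil .
\]
Then $m=O(T^3\gamma^{-4}\log^3(2T/\delta))$. For a coordinate $i$ that is free in $\pi$, let $\lbar_i(\pi)=\E_{\by\sim\pi}[\lambda^{\by}_i]$. These numbers sum to at most $T$.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.92\linewidth}
\smallskip
$\textsc{Explore}(D)$

\smallskip
{\bf Given:} Query access to $x\in\zo^N$.\\
{\bf Output:} A restriction consistent with $x$.
\begin{enumerate}
\item Let $\pi$ be the empty restriction.
\item Repeat $D$ times:
\begin{enumerate}
\item Select at most one free coordinate, where $i$ is selected with probability $\lbar_i(\pi)/T$.
\item If $i$ was selected, query $x_i$ and add the answer to $\pi$.
\end{enumerate}
\item Return $\pi$.
\end{enumerate}
\end{minipage}}
\caption{Querying according to the certificate of a random consistent input.}
\label{fig:explore}
\end{figure}

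\paragraph{Main structural result.} The algorithm in Figure~\ref{fig:explore} almost always pins down the value of $f$.

\begin{lemma}\label{lem:main}
Let $D\ge 2m$. Let $\bx$ be uniform, let $\bpi$ be the output of $\textsc{Explore}(D)$ on $\bx$, and let $\by\sim\bpi$ be a fresh sample. Then
\[
\Pr\big[\,|f(\bx)-f(\by)|>8\gamma\,\big]\le\delta .
\]
\end{lemma}

Theorem~\ref{thm:sim} follows by averaging. Fix the randomness of $\textsc{Explore}(2m)$ so that the probability above remains at most $\delta$. This gives a decision tree of depth at most $2m$. Label each leaf with $f(y)$, for the input $y$ at that leaf that minimizes the conditional probability of error.

\subsection{Useful facts for the proof of Lemma~\ref{lem:main}}

A {\sl fractional certificate} for a boolean function $G$ at $x$ is a nonnegative vector $c^x$ with $c^x(\Delta(x,y))\ge1$ whenever $G(y)\ne G(x)$. The all-ones vector is always one. We use the following inequality of Turturean, in the form stated in the exposition~\cite{BDST26b}.

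\begin{fact}[Weighted all-pairs inequality~\cite{Tur26}]\label{fact:allpairs}
Let $G$ be a nonconstant boolean function on a cube, with a fractional certificate $c^x$ at each input $x$, and let $w$ be a vector of positive weights. For $\bx$ and $\by$ independent and uniform,
\[
\sum_i\frac{\Inf_i(G)}{w_i}\ \ge\ 4\,\E\Bigg[\frac{\Ind[G(\bx)=1,\ G(\by)=0]}{\sum_{i\in\Delta(\bx,\by)}w_i\,c^{\bx}_i\,c^{\by}_i}\Bigg].
\]
The denominator is positive whenever the numerator is $1$, and the ratio is read as $0$ otherwise.
\end{fact}

The slack $\gamma$ allows $f$ to jump along every edge of the cube, so $f$ itself may have large total influence. We work with its {\sl envelope}
\[
F(x)=\max_{z\in\zo^N}\big\{f(z)-\lambda^z(\Delta(z,x))\big\}.
\]
A similar construction is used in~\cite{HMP26} to extend partial functions.

\begin{proposition}\label{prop:envelope}
For every $x$, we have $f(x)\le F(x)\le\min\{f(x)+\gamma,1\}$. Moreover, there is a nonnegative vector $\nu^x$ with $\|\nu^x\|_1\le T$ such that
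\begin{equation}\label{eq:onesided}
F(x')\ge F(x)-\nu^x(\Delta(x,x'))\qquad\text{for all }x'.
\end{equation}
\end{proposition}

\begin{proof}
Taking $z=x$ gives $F(x)\ge f(x)$. Every term of the maximum is at most $1$, and at most $f(x)+\gamma$ by smoothness at $z$. For~\eqref{eq:onesided}, let $z$ attain the maximum for $x$, set $\nu^x=\lambda^z$, and use $\Delta(z,x')\subseteq\Delta(z,x)\cup\Delta(x,x')$.
\end{proof}

\begin{definition}[Tilted influences]
For a restriction $\pi$ and a free coordinate $i$, let
\[
Z(\pi)=\E_{\bx\sim\pi}\big[e^{\beta F(\bx)}\big],\qquad
I_i(\pi)=\E_{\bx\sim\pi}\big|e^{\beta F(\bx)}-e^{\beta F(\bx^{\oplus i})}\big|,\qquad
\Phi(\pi)=\sum_{i\text{ free}}I_i(\pi).
\]
\end{definition}

\begin{proposition}\label{prop:potential}
For every $\pi$, we have $\Phi(\pi)\le2\beta T\,Z(\pi)$. If $\pi_0$ and $\pi_1$ are the two extensions of $\pi$ that fix a free coordinate $i$, then
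\[
\tfrac12\big(\Phi(\pi_0)+\Phi(\pi_1)\big)=\Phi(\pi)-I_i(\pi).
\]
\end{proposition}

\begin{proof}
By~\eqref{eq:onesided}, $e^{\beta F(x^{\oplus i})}\ge e^{\beta F(x)}(1-\beta\nu^x_i)$. Since $\bx$ and $\bx^{\oplus i}$ are exchangeable,
\[
I_i(\pi)=2\,\E_{\bx\sim\pi}\big(e^{\beta F(\bx)}-e^{\beta F(\bx^{\oplus i})}\big)_+\le 2\beta\,\E_{\bx\sim\pi}\big[e^{\beta F(\bx)}\nu_i^{\bx}\big].
\]
Summing over $i$ gives the first claim. The second holds because $I_j(\pi)=\frac12(I_j(\pi_0)+I_j(\pi_1))$ for every free $j\ne i$.
\end{proof}

\subsection{The drop in potential}

For each $\pi$, fix a median $a(\pi)\in[0,1]$ of $f$ under $\pi$. Thus $f(\bx)\le a(\pi)$ and $f(\bx)\ge a(\pi)$ each hold with probability at least $\frac12$ for $\bx\sim\pi$. We first bound the influences of a single threshold of $F$. Thresholding and then integrating over the threshold is also how~\cite{Tur26,HMP26} pass from boolean to real-valued functions.

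\begin{lemma}\label{lem:threshold}
Fix $\pi$ and $s\ge a(\pi)+3\gamma$. Let $G_s(x)=\Ind[F(x)>s]$, viewed as a function of the free coordinates of $\pi$. Then
\[
\sum_{i\text{ free}}\lbar_i(\pi)\,\Inf_i(G_s)\ \ge\ \frac\gamma T\,\E_{\bx\sim\pi}\big(F(\bx)-s\big)_+ .
\]
\end{lemma}

\begin{proof}
All inputs in this proof are consistent with $\pi$, and all vectors are restricted to the free coordinates. Let $B=\{y:f(y)\le a(\pi)\}$, so that $\Pr[\by\in B]\ge\frac12$. Every $y\in B$ has $F(y)\le a(\pi)+\gamma<s$, so $G_s$ vanishes on $B$. If $G_s$ is identically zero then so is the right side. We may therefore assume that $G_s$ is nonconstant.

We assign fractional certificates for $G_s$ as follows.
\begin{itemize}
\item[$\circ$] If $G_s(x)=1$, let $c^x=\nu^x/(F(x)-s)$. This is valid: if $F(x')\le s$ then $\nu^x(\Delta(x,x'))\ge F(x)-s$ by~\eqref{eq:onesided}.
\item[$\circ$] If $y\in B$, let $c^y=\lambda^y/\gamma$. This is valid: if $F(x')>s$ then
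\[
f(y)+3\gamma\le s<F(x')\le f(x')+\gamma\le f(y)+2\gamma+\lambda^y(\Delta(y,x')).
\]
\item[$\circ$] Every other input receives the all-ones vector.
\end{itemize}
Let $\xi>0$ and $w_i=1/(\lbar_i(\pi)+\xi)$, and put $K(x,y)=\sum_iw_i\,\nu^x_i\,\lambda^y_i$. When $G_s(x)=1$ and $y\in B$, the denominator in Fact~\ref{fact:allpairs} is at most $K(x,y)/(\gamma(F(x)-s))$, and in particular $K(x,y)>0$. Keeping only these pairs, we get
\begin{equation}\label{eq:pairs}
\sum_i\big(\lbar_i(\pi)+\xi\big)\Inf_i(G_s)\ \ge\ 4\gamma\,\E_{\bx}\Big[\big(F(\bx)-s\big)_+\,\E_{\by}\frac{\Ind[\by\in B]}{K(\bx,\by)}\Big].
\end{equation}
Fix $x$ with $G_s(x)=1$. By the choice of weights, $\E_{\by}K(x,\by)=\sum_iw_i\,\nu^x_i\,\lbar_i(\pi)\le T$. By Cauchy--Schwarz,
\[
\frac14\le\Pr[\by\in B]^2\le\E_{\by}\big[K(x,\by)\big]\cdot\E_{\by}\frac{\Ind[\by\in B]}{K(x,\by)} .
\]
So the inner expectation in~\eqref{eq:pairs} is at least $1/(4T)$. Letting $\xi\to0$ proves the lemma.
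\end{proof}

\begin{definition}
A restriction $\pi$ is {\sl top-heavy} if $Z(\pi)>4\,e^{\beta(a(\pi)+3\gamma)}$.
\end{definition}

\begin{lemma}\label{lem:drop}
If $\pi$ is top-heavy then
\[
\sum_{i\text{ free}}\frac{\lbar_i(\pi)}{T}\,I_i(\pi)\ge\kappa\,\Phi(\pi)
\qquad\text{and}\qquad
\Phi(\pi)\ge\frac{\gamma}{\beta T^2}.
\]
\end{lemma}

\begin{proof}
Let $b=a(\pi)+3\gamma$. For $u\le v$ we have $e^{\beta v}-e^{\beta u}=\int_u^v\beta e^{\beta s}\,ds$, and so
\[
I_i(\pi)=\int_{-\infty}^{\infty}\beta e^{\beta s}\,\Inf_i(G_s)\,ds .
\]
Discarding the range $s<b$ and applying Lemma~\ref{lem:threshold},
\[
\sum_i\lbar_i(\pi)I_i(\pi)\ \ge\ \frac\gamma T\,\E_{\bx\sim\pi}\int_b^\infty\beta e^{\beta s}\big(F(\bx)-s\big)_+\,ds .
\]
Fix $x$ and let $v=\beta(F(x)-b)$. The integral equals $\beta^{-1}e^{\beta b}(e^v-1-v)$ if $v\ge0$, and it equals $0$ if $v<0$. In both cases it is at least $\beta^{-1}e^{\beta b}(\frac12e^v-1)$, where in the first case we use $e^v\ge2v$. Therefore
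\begin{equation}\label{eq:drop}
\sum_i\frac{\lbar_i(\pi)}T\,I_i(\pi)\ \ge\ \frac{\gamma}{\beta T^2}\Big(\frac{Z(\pi)}2-e^{\beta b}\Big)\ \ge\ \frac{\gamma\,Z(\pi)}{4\beta T^2},
\end{equation}
because $\pi$ is top-heavy. The first claim follows from $Z(\pi)\ge\Phi(\pi)/(2\beta T)$, which is Proposition~\ref{prop:potential}. For the second, the left side of~\eqref{eq:drop} is at most $\Phi(\pi)$, and $Z(\pi)>4$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}

Let $\bpi_t$ be the restriction after $t$ steps of \textsc{Explore}. Conditioned on the first $t$ steps, $\bx$ is uniform subject to $\bpi_t$. The same is true of $\by$, since $\bx$ and $\by$ have the same distribution conditioned on the entire execution.

\begin{lemma}\label{lem:few}
With probability at least $1-\delta/4$, at most $m$ of $\bpi_0,\ldots,\bpi_{2m}$ are top-heavy.
\end{lemma}

\begin{proof}
Let $\bm n_t$ be the number of indices $t'<t$ for which $\bpi_{t'}$ is top-heavy. By Proposition~\ref{prop:potential}, a step taken at $\pi$ lowers $\Phi$ by $\sum_i\lbar_i(\pi)I_i(\pi)/T$ in expectation. This is always nonnegative, and by Lemma~\ref{lem:drop} it is at least $\kappa\Phi(\pi)$ when $\pi$ is top-heavy. Hence
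\[
\bm M_t=(1-\kappa)^{-\bm n_t}\,\Phi(\bpi_t)
\]
is a nonnegative supermartingale. Since $F\le1$, Proposition~\ref{prop:potential} gives $\bm M_0\le2\beta Te^\beta$.

Stop at the $(m+1)$-st top-heavy restriction, or at time $2m$ if there is none. In the former event, Lemma~\ref{lem:drop} shows that the stopped value is at least $e^{\kappa m}\gamma/(\beta T^2)$. By optional stopping, this event has probability at most
\[
\frac{2\beta^2T^3}{\gamma}\,e^{\beta-\kappa m}=\frac{e^{\beta-\kappa m}}{4\kappa}\le\frac\delta4 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
If $\pi$ is not top-heavy then, by $f\le F$ and Markov's inequality,
\[
\Pr_{\bx\sim\pi}\big[f(\bx)>a(\pi)+4\gamma\big]\le Z(\pi)\,e^{-\beta(a(\pi)+4\gamma)}\le4e^{-\beta\gamma}=\frac\delta8 .
\]
The function $1-f$ is smooth with the same certificates, so \textsc{Explore} behaves identically for it. Call $\pi$ {\sl bottom-heavy} if it is top-heavy for $1-f$, defined using the envelope of $1-f$ and the median $1-a(\pi)$. Lemma~\ref{lem:few} and the bound above apply to $1-f$ as well.

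It follows that, with probability at least $1-\delta/2$, one of the $2m+1$ restrictions $\bpi_0,\ldots,\bpi_{2m}$ is neither top-heavy nor bottom-heavy. Condition on the execution up to the first such restriction $\pi$. Each of $\bx$ and $\by$ is uniform subject to $\pi$, so each of $f(\bx)$ and $f(\by)$ is within $4\gamma$ of $a(\pi)$ except with probability $\delta/4$. The total failure probability is at most $\delta/2+2\cdot\delta/4=\delta$.
\end{proof}

\subsection{Technical remarks}

\paragraph{Comparison with \cite{CKT26}.}
Their simulator also queries coordinates of large expected weight. Their analysis concerns the query weights of a quantum algorithm: it bounds the Euclidean norm of these weights and then appeals to concentration of measure. Ours places no condition on how $\lambda^x$ varies with $x$, and this is why it applies to every smooth function. They also remark, without giving a proof, that an argument based on each coordinate's share of the total influence can be made to work for quantum algorithms. Lemma~\ref{lem:drop} is a statement of this kind for the tilted function.

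\section{Our reduction: Proof of Theorem~\ref{thm:szk}}

Fix an instance $(C_0,C_1)$ of $\SD^R_{9/10}$ of length $n$, with distance function $f$. By padding, assume that both circuits take $\ell\le n$ random bits.

\subsection{Replacing the fresh input}

We need two standard results on constant-depth circuits with unbounded fan-in. The first is the circuit form of Stockmeyer's relativized approximate counting.

\begin{fact}[\cite{Sto85}]\label{fact:count}
For every $M$ and every real $k>0$ there is a circuit $\mathrm{Thr}_k$ on $M$ bits, of absolutely bounded depth and size $2^{\poly(\log 2M)}$, that accepts all inputs with at least $k$ ones and rejects all inputs with fewer than $0.99k$ ones.
\end{fact}

\begin{fact}[\cite{Bra10}]\label{fact:braverman}
For every $d$ there is a constant $c$ such that, for $S\ge2$ and $\delta\in(0,\frac12)$, the following holds. Replacing the uniform distribution by any $(\log(S/\delta))^c$-wise independent distribution changes the acceptance probability of a depth-$d$, size-$S$ circuit by at most $\delta$.
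\end{fact}

\begin{lemma}\label{lem:ac0}
For every $s\in[0,1)$ there is a circuit $\Gamma_s$ on $N$ bits, of absolutely bounded depth and size $2^{\poly(n)}$, such that $\Gamma_s(x)=0$ if $f(x)\le s$ and $\Gamma_s(x)=1$ if $f(x)>s+\frac1{50}$.
\end{lemma}

\begin{proof}
For $b\in\zo$, a random string $r\in\zo^\ell$, and an output $u$, the bit $e_{b,r,u}(x)=\Ind[C_b^x(r)=u]$ is computed by a decision tree of depth $q$, and hence by a DNF of size $2^{O(n)}$. Let $p_b(u)=\sum_re_{b,r,u}(x)$ and $p(u)=\min\{p_0(u),p_1(u)\}$. Then
\[
\sum_up(u)=2^\ell\,(1-f(x)).
\]
For each $u$ and each integer $1\le k\le2^\ell$, compute the bit
\[
t_{u,k}=\mathrm{Thr}_k\big((e_{0,r,u})_r\big)\wedge\mathrm{Thr}_k\big((e_{1,r,u})_r\big).
\]
It is $1$ if $k\le p(u)$, and it is $0$ if $k>p(u)/0.99$. So the number $S$ of pairs $(u,k)$ with $t_{u,k}=1$ satisfies
\[
2^\ell(1-f(x))\le S\le 2^\ell(1-f(x))/0.99 .
\]
Let $k^\star=2^\ell(1-s)$. If $f(x)\le s$ then $S\ge k^\star$. If $f(x)>s+\frac1{50}$ then $1-f(x)<0.98(1-s)$, and so $S<0.99k^\star$. We take $\Gamma_s$ to be the negation of $\mathrm{Thr}_{k^\star}$ applied to the bits $t_{u,k}$.
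\end{proof}

\subsection{A randomized reduction}

Set $T=2q$, $\gamma=\frac1{40}$, and $\delta=4^{-n}$. By Lemma~\ref{lem:sd-smooth}, $f$ is $(T,\gamma)$-smooth. Let $D=O(n^6)$ be large enough for Lemma~\ref{lem:main}. Let $t=\poly(n)$ be large enough for Fact~\ref{fact:braverman} to apply, with error $\delta$, to the circuits of Lemma~\ref{lem:ac0}.

We use the standard $t$-wise independent family in which $\bh_i$ is the first bit of the value at $i$ of a random polynomial of degree less than $t$ over a field of size $2^{O(n)}$. Its members can be sampled in polynomial time and have polynomial-size circuits. Write $h^\pi$ for the string that agrees with $\pi$ on the fixed coordinates and with $h$ on the free ones.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.92\linewidth}
\smallskip
$\textsc{Remove-Oracle}(C_0,C_1)$

\smallskip
{\bf Given:} Two circuits with $R$-gates, and query access to $R$.\\
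{\bf Output:} Two circuits with no oracle gates.
\begin{enumerate}
\item Let $\pi$ be the empty restriction. Repeat $D$ times:
\begin{enumerate}
\item Choose $b\in\zo$ and $j\in[q]$ uniformly. Run $C_b$ on fresh random bits. Answer its queries according to $\pi$ where $\pi$ is defined, and with consistently reused random bits elsewhere.
\item Let $i$ be the $j$-th query of this run. If $i$ is free in $\pi$, query $R(i)$ and add the answer to $\pi$.
\end{enumerate}
\item Sample $h$ from the $t$-wise independent family.
\item Return $C_0$ and $C_1$ with every $R$-gate replaced by a circuit for $h^\pi$.
\end{enumerate}
\end{minipage}}
\caption{The reduction to unrelativized Statistical Difference.}
\label{fig:reduction}
\end{figure}

\begin{lemma}\label{lem:reduction}
The algorithm in Figure~\ref{fig:reduction} runs in polynomial time. Except with probability $4\delta$ over $\bR$ and its own coins, the following holds: if the input is a YES (respectively NO) instance of $\SD^{\bR}_{9/10}$, then the output is a YES (respectively NO) instance of $\SD_{2/3}$.
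\end{lemma}

\begin{proof}
The running time is clear. Step 1(a) simulates $C_b^{\by}$ for $\by\sim\pi$. By the formula in Lemma~\ref{lem:sd-smooth}, each free $i$ is then selected with probability $\lbar_i(\pi)/T$. So Step 1 is exactly $\textsc{Explore}(D)$, run on the truth table $\bx$ of $\bR$.

The output circuits are at distance $f(\bh^{\bpi})$. Conditioned on $\bpi=\pi$, the string $\bh$ is independent of $\bx$, and so is a fresh sample $\by\sim\pi$. Restricting a circuit increases neither its size nor its depth. Hence Lemma~\ref{lem:ac0} and Fact~\ref{fact:braverman} give
\[
\Pr\big[f(\bh^\pi)<\tfrac23\big]\le\Pr\big[\Gamma_{2/3}(\bh^\pi)=0\big]\le\Pr\big[\Gamma_{2/3}(\by)=0\big]+\delta\le\Pr\big[f(\by)\le\tfrac23+\tfrac1{50}\big]+\delta .
\]
Multiply by $\Pr[f(\bx)\ge\frac9{10}\mid\bpi=\pi]$ and average over $\pi$. Since $\frac9{10}-\frac23-\frac1{50}>\frac15=8\gamma$, Lemma~\ref{lem:main} yields
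\[
\Pr\big[f(\bx)\ge\tfrac9{10}\text{ and }f(\bh^{\bpi})<\tfrac23\big]\le\Pr\big[\,|f(\bx)-f(\by)|>8\gamma\,\big]+\delta\le2\delta .
\]
For NO instances, take $s=\frac13-\frac1{50}$. In the same way,
\[
\Pr\big[f(\bh^\pi)>\tfrac13\big]\le\Pr\big[\Gamma_s(\bh^\pi)=1\big]\le\Pr\big[f(\by)>s\big]+\delta .
\]
Since $s-\frac1{10}>8\gamma$, the event that $f(\bx)\le\frac1{10}$ and $f(\bh^{\bpi})>\frac13$ also has probability at most $2\delta$.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:szk}]
For large $n$, the reduction uses fewer than $2^{n+1}$ coins. As in~\cite{BG81}, we read them from the values of $\bR$ on strings of length $n+1$. These values are independent of $\bx$, so Lemma~\ref{lem:reduction} continues to apply, and the reduction is now deterministic given the oracle.

It errs on some instance of length $n$ with probability at most $2^n\cdot4\cdot4^{-n}$, which is summable in $n$. By the Borel--Cantelli lemma, with probability $1$ it errs on only finitely many instances, and these can be corrected with a finite table. Thus $\SD^{\bR}_{9/10}$ reduces to $\SD_{2/3}$ with probability $1$. Fact~\ref{fact:complete} extends this to all of $\SZK^{\bR}$.
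\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
If $\SZK\subseteq\mathcal C$, compose the reduction of Theorem~\ref{thm:szk} with a $\mathcal C$ algorithm for $\SD_{2/3}$. When $\mathcal C=\BPP$, reduce the error of this algorithm to $4^{-n}$ and read its coins from $\bR$. The union bound above shows that $\SD_{2/3}\in\cls{P}^{\bR}$ with probability $1$, and hence that $\SZK^{\bR}=\cls{P}^{\bR}$.

The converse is the usual argument~\cite{BG81,FR99}. Suppose that $\SZK^{\bR}\subseteq\mathcal C^{\bR}$ with positive probability. There are countably many machines, so a single polynomial-time machine solves $\SD_{2/3}$ with error at most $\frac13$ for a set of oracles of positive measure. By the Lebesgue density theorem, we can fix finitely many oracle values so that this set has conditional measure at least $0.99$. With the remaining values random, the machine is correct on each instance with probability at least $0.99\cdot\frac23>0.6$. If it makes $k$ queries, these values can be replaced by $2k$-wise independent ones without changing its output distribution, even when the queries are quantum~\cite{Zha12}. Hence $\SD_{2/3}\in\mathcal C$, and so $\SZK\subseteq\mathcal C$.
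\end{proof}

\section{Quantum zero knowledge: Proof of Theorem~\ref{thm:qszk}}

By Fact~\ref{fact:complete}, it suffices to show that $\QSD^{O,\bR}_{9/10}\in\cls{P}^{O,\bR}$ with probability $1$. Fix an instance of length $n$. Its $O$-gates are fixed unitaries, so Lemma~\ref{lem:qsd-smooth} applies to its distance function $f$, viewed as a function of the truth table of $R$.

\paragraph{A good tree exists.}
Given the instance and $x\in\zo^N$, we can compute in space $2^{\poly(n)}$ a rational number $\widehat f(x)$ within $0.01$ of $f(x)$. To do so, we evaluate the $O$-gates directly and calculate with the $2^{O(n)}$-dimensional matrices of the two circuits. Call a boolean decision tree {\sl good} if, for all but a $4^{-n}$ fraction of $x$, it outputs $1$ when $\widehat f(x)\ge0.89$ and outputs $0$ when $\widehat f(x)\le0.11$.

Apply Theorem~\ref{thm:sim} with $\gamma=\frac1{40}$, $T=4q^2/\gamma$, and $\delta=4^{-n}$, and round each leaf to the nearest bit. The estimates are within $0.2$ of $f$ outside a $4^{-n}$ fraction of inputs, so the resulting tree is good. Its depth is at most a fixed polynomial $D(n)$.

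\paragraph{The oracle $O$ finds it.}
A tree of depth $D(n)$ has a description of length $2^{\poly(n)}$. We can test whether it is good in space $2^{\poly(n)}$ by enumerating all $x\in\zo^N$. So the first good tree in lexicographic order can be found in exponential space. In particular, there is a language in $\cls{EXPSPACE}$ that, given the instance and a path in this tree, specifies the bits of the next query or of the leaf label.

A polynomial-time algorithm can therefore follow the tree, using $O$ to learn each query and $R$ to answer it. YES instances have $\widehat f\ge0.89$ and NO instances have $\widehat f\le0.11$, so the algorithm errs on a given instance with probability at most $4^{-n}$ over $\bR$. By a union bound and the Borel--Cantelli lemma, with probability $1$ it errs on only finitely many instances, which we correct with a finite table.

This proves that $\QSZK^{O,\bR}=\cls{P}^{O,\bR}$ with probability $1$. The final statement of the theorem follows because $\QSZK^{R}\subseteq\QSZK^{O,R}$ and $O$ can be evaluated without querying $R$.\hfill$\square$

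\end{document}
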